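# Gapped quantum spin systems seen from an excitation: Existence of particles in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** A gapped quantum spin system on $\mathbb Z^d$ need not have particles, because its excitations may grow without bound or split into charges. We prove that these are the only obstructions, and deduce that stable invertible ground states and the AKLT model on the hexagonal lattice have isolated analytic particle bands.

## 1 Introduction

A quantum spin system has a copy of $\mathbb C^q$, $q\ge2$, at each site of $\mathbb Z^d$. Its observables form the norm closure $\mathfrak A$ of the local operators, on which $\mathbb Z^d$ acts by translations $\tau_x$. A local self-adjoint operator $h$ defines the derivation $\delta(A)=\sum_x[\tau_x(h),A]$ and the dynamics $\alpha_t=e^{it\delta}$. Let $\omega$ be a translation-invariant ground state, so that $\omega(A^*\delta(A))\ge0$ for local $A$. We let $\mathfrak A$ act on the GNS space $\mathcal H$ of $\omega$, with cyclic vector $\Omega$. Time and space translations are implemented by unitaries $e^{itH}$ and $U_x=e^{ix\cdot P}$ fixing $\Omega$. See [7] for background.

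Let $S\subseteq\mathbb R\times\mathbb T^d$ be the joint spectrum of $(H,P)$ on $\Omega^\perp$, and let $\gamma$ be the lowest energy in $S$. The state is *gapped* if $\gamma>0$. We write $\mathcal H(\Delta)$ for the spectral subspace of a set $\Delta$, and $\mathcal H_E$ for that of $\{H\le E\}$.

Gapped systems are usually described in terms of particles. We call $\kappa\in S$ a *particle point* if there are an open neighborhood $\Delta=I\times O$ of $\kappa$ and local operators $A_1,\dots,A_\nu$ such that
$$
(u_1,\dots,u_\nu)\mapsto\sum_i u_i(P)\,1_\Delta(H,P)A_i\Omega \tag{1.1}
$$
is a bounded bijection from $L^2(O;\mathbb C^\nu)$ to $\mathcal H(\Delta)$, under which $H$ is multiplication by a real-analytic matrix function of the momentum. Near such a point, $S$ consists of finitely many bands isolated from the rest of the spectrum.

Haag and Swieca [11] asked when a local quantum theory describes particles. For spin systems, Haegeman et al. [12] showed that isolated bands can be approximated using local operators, and Bachmann, Dybalski and Naaijkens [4] built a scattering theory on them. Both works assume that the bands exist. Existence is known for weak perturbations of independent spins, see Yarotsky [26]. There are also results for particular models, such as the Ornstein–Zernike theory of the Ising model [10] and a recent preprint on the $O(3)$ field in one space dimension [21]. For $d\ge2$ we know of no general existence theorem beyond perturbation theory. Nor do we know of one for the hexagonal AKLT model [1], whose gap was established in [17, 22].

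The gap alone is not enough. In the toric code [16], the states of energy $\gamma$ are pairs of anyons at arbitrary distance, and no point of energy $\gamma$ is a particle point. The same happens in the classical Ising chain, where flipped intervals of all lengths have equal energy.

In this paper we show that these examples display the only two obstructions. Let $\Lambda_r=[-r,r]^d\cap\mathbb Z^d$, let $\mathfrak A(\Lambda_r)$ be the algebra of operators supported there, and set
$$
\|A\|_m=\|A\|+\sup_{r\ge1}r^m\operatorname{dist}(A,\mathfrak A(\Lambda_r)).
$$
The *almost local* operators, for which all these norms are finite, form an algebra $\mathfrak A_\infty$. Let $\mathcal L=\{A\in\mathfrak A_\infty:A\Omega=0\}$. We say that an energy $E\ge0$ is *good* if:

**(G1)** $\sum_x\|\tau_x(A)\psi\|^2<\infty$ for all $A\in\mathcal L$ and $\psi\in\mathcal H_E$;

**(G2)** every weak\* limit of states given by density matrices on $\mathcal H_E$ is *normal*, that is, given by a density matrix on $\mathcal H$.

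The first condition says that the mean number of excited sites is finite. The second says that no charge is left behind when part of an excitation is sent to infinity. Let $E_*\in[\gamma,\infty]$ be the supremum of the good energies.

We call $\omega$ *stable* if for each $A\in\mathcal L$ there is $C_A$ with $\sum_x\tau_x(A^*A)\le C_AH$. Equivalently, $\omega$ remains a ground state when $h$ is replaced by $h-\varepsilon A^*A$ with $\varepsilon$ small. Stability implies (G1) at every energy.

As in [14], $\omega$ is *invertible* if there are a state $\omega'$ of a second spin system on $\mathbb Z^d$ and an automorphism $\beta$ with two properties. The state $(\omega\otimes\omega')\circ\beta$ is a pure product state. For each $m$, the norm $\|\tau_{-x}\beta(A)\|_m$ is bounded over sites $x$ and contractions $A$ supported at $x$. This class includes the trivial and the symmetry-protected phases.

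**Proposition 1.1.** *The state $\omega$ is gapped and stable, and $E_*=\infty$, in each of the following cases:*

1. *$\omega$ is gapped, stable and invertible;*
2. *$\omega$ is the zero-energy state of the spin-$3/2$ AKLT model on the hexagonal lattice.*

*Moreover, if $\omega$ is gapped and stable with $E_*=\infty$, and $v$ is local and self-adjoint, then for small $|s|$ the interaction $h+sv$ has a translation-invariant ground state with the same three properties.*

The second case uses an inequality of Pomata and Wei [22], whose published verification includes a numerical eigenvalue computation.

Our main result is the following.

**Theorem 1.2.** *Let $\omega$ be a gapped translation-invariant ground state on $\mathbb Z^d$. A point of $S$ with energy below $E_*$ is a particle point if and only if it does not belong to $S+S$. Moreover,*
$$
\inf\{E:(E,p)\in S\text{ is not a particle point}\}=\min\{2\gamma,E_*\}.
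$$

This is an analogue of the Hunziker–van Winter–Zhislin theorem, for systems with no conserved particle number. In all cases of Proposition 1.1, the spectrum in $[\gamma,2\gamma)$ is a nonempty union of particle bands. By induction on the energy and Lemma 2.5 below, $S$ is then exactly the set of finite sums of particle points. We do not exclude flat bands, and we do not study charged sectors.

Theorem 1.2 is proved in Section 2, and Proposition 1.1 in Section 3. The plan has parallels in the work of Andjel, Ezanno, Groisman and Rolla [2] on the subcritical contact process, whose viewpoint modulo translations and term "break point" we adopt. To obtain an eigenvector, they work modulo translations and show that the process keeps returning to small configurations. To separate what is near the observer from the rest, they find a *break point*, next to which the process is empty. A second survivor then costs a second exponential factor.

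One would like to follow the excited sites in the same way. But an entangled ground state has no configurations, there is no edge when $d\ge2$, and correlation inequalities are unavailable. We look at the system from a typical excitation instead, as Sturm and Swart [24] do for the contact process. Emptiness is measured by almost local operators, which we construct from the gap alone. A break point then splits the energy and momentum into two points of $S$.

The use of $\mathcal L$ to count excitations goes back to Araki and Haag [3]. The limit taken in Subsection 2.3 is a variant of the particle weights of Buchholz, Porrmann and Stein [9].

## 2 The spectrum below the threshold

This section proves Theorem 1.2. Subsection 2.1 recalls locality estimates, and Subsection 2.2 restates the definition of a particle point as an inequality. In Subsection 2.3 we define vacuum tests and break points, and prove the theorem assuming that break points exist. They are found in Subsection 2.4. The bands are constructed in Subsection 2.5.

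Throughout the section $\omega$ is gapped, so $\mathfrak A$ acts irreducibly on $\mathcal H$ by [7, Proposition 5.3.19]. Constants may change from line to line.

### 2.1 Locality estimates

Let $A,B$ be local contractions whose supports are at distance $D\ge1$, the smaller support having $n$ sites. The Lieb–Robinson bound and the exponential clustering theorem [13, 19], as stated in [4, Section 2], give
$$
\|[\alpha_t(A),B]\|\le Cn\,e^{C|t|-\mu D},\qquad |\omega(AB)-\omega(A)\omega(B)|\le Cn\,e^{-\mu D}, \tag{2.1}
$$
with $\mu>0$. The first bound holds uniformly over interactions of bounded range and strength.

We use the following standard consequences, see also [4, Section 3]. The algebra $\mathfrak A_\infty$ is a separable Fréchet space in which local operators are dense, and
$$
\|AB\|_m\le2\big(\|A\|\,\|B\|_m+\|A\|_m\|B\|\big).
$$
For $a=(t,x)$ put $\alpha_a=\tau_x\alpha_t$. Then $a\mapsto\alpha_a(A)$ is continuous in $\mathfrak A_\infty$, and $\|\alpha_a(A)\|_m\le C_m(1+|a|)^m\|A\|_m$. The set $\mathcal L$ is a closed left ideal, invariant under $\alpha_a$. Also,
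$$
\|[A,\tau_x(B)]\|+|\omega(A\tau_x(B))-\omega(A)\omega(B)|\le C_m(1+|x|)^{-m}\|A\|_m\|B\|_m. \tag{2.2}
$$

Let $\mathcal D=\{A\Omega:A\in\mathfrak A_\infty,\ \omega(A)=0\}$. If $\omega(A)=0$, the Schur test applied to the Gram matrix of the vectors $U_xA\Omega$ gives
$$
\sum_x|\langle A\Omega,U_x\psi\rangle|^2\le C\|A\|_{d+1}^2\|\psi\|^2 . \tag{2.3}
$$

For $f\in C_c^\infty(\mathbb R\times\mathbb T^d)$ write $f(k)=\int\check f(a)e^{ik\cdot a}\,da$, where the integral includes the sum over $x$. The operator $A_f=\int\check f(a)\alpha_a(A)\,da$ is almost local, and for compact $\Delta$,
$$
A_f\Omega=f(H,P)A\Omega,\qquad (A_f)^*\Omega=\bar f(-H,-P)A^*\Omega,\qquad A_f\mathcal H(\Delta)\subseteq\mathcal H(\Delta+\operatorname{supp}f). \tag{2.4}
$$
A *filter of width $\eta$* is a real even function $g\in C_c^\infty(-\eta,\eta)$ of the energy alone, with $g(0)=1$.

### 2.2 Tight points

**Definition** (Tight point). A point $\kappa\in S$ is *tight* if there are a neighborhood $\Delta$ of $\kappa$ and finitely many local operators $A_i$, with $\omega(A_i)=0$, such that
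$$
\|\psi\|^2\le\sum_i\sum_x|\langle A_i\Omega,U_x\psi\rangle|^2\qquad\text{for all }\psi\in\mathcal H(\Delta). \tag{2.5}
$$

This plays the part of positive recurrence. Modulo translations, finitely many local states detect every vector of $\mathcal H(\Delta)$.

**Lemma 2.1.** *A point of $S$ is a particle point if and only if it is tight.*

The proof is in Subsection 2.5.

### 2.3 Vacuum tests and break points

Let $r_j=2^{(2d)^j}$. The operator $e_j$ below tests whether $\Lambda_{r_j}$ contains an excitation. It is constructed in Subsection 2.4.

**Lemma 2.2** (Vacuum tests). *Let $0<\eta<\gamma$. There are self-adjoint $e_1,e_2,\ldots\in\mathcal L$ with $e_j\mathcal H_E\subseteq\mathcal H_{E+\eta}$ for all $E$ and $\|e_j\|_m\le C_mr_j^{dm}$ for all $m$, having the following property. Put $Q_1=1$ and $Q_{j+1}=Q_j(1-e_j)$. For each $k\ge1$ there is $m$ such that:*

*(a) for $A\in\mathcal L$, we have $A=\sum_jAQ_je_j$ and $\|AQ_j\|\le C_kr_j^{-k}\|A\|_m$;*

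*(b) for self-adjoint $Z\in\mathcal L$ and $\psi\in\mathcal H$, we have $|\langle\psi,Z\psi\rangle|\le C_k\|Z\|_m\sum_jr_j^{-k}\|e_j\psi\|^2$.*

Write $N_A(\psi)=\sum_x\|AU_x\psi\|^2$. Suppose that (G1) holds at $E$. The uniform boundedness principle, applied first in $\psi$ and then in $A$, gives $m_0$ such that
$$
N_A(\psi)\le C\|A\|_{m_0}^2\|\psi\|^2\qquad\text{for }A\in\mathcal L,\ \psi\in\mathcal H_E. \tag{2.6}
$$

Now fix $\kappa=(E,p)\in S$ with $E<E_*$, and suppose that $\kappa$ is not tight. Choose $0<\eta<\gamma$ such that $E+2\eta$ is good. We use (2.6) at that energy. Let $\Delta_n$ be compact neighborhoods decreasing to $\kappa$, with energies in $(0,E+\eta]$.

Let $A_1,A_2,\dots$ span the local operators of mean zero. Since (2.5) fails on $\Delta_n$ for $nA_1,\dots,nA_n$, there are unit vectors $\psi_n\in\mathcal H(\Delta_n)$ such that
$$
\sum_x|\langle\varphi,U_x\psi_n\rangle|^2\to0 \tag{2.7}
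$$
for each $\varphi=A_i\Omega$. By (2.3), this extends to every $\varphi\in\mathcal D$.

By (2.6) and separability, along a subsequence the limits
$$
(A,B)=\lim_n\sum_x\langle AU_x\psi_n,BU_x\psi_n\rangle
$$
exist for all $A,B\in\mathcal L$. Let $\mathcal K$ be the Hilbert space defined by this form, and let $[A]$ be the class of $A$. Then $\|[A]\|\le C\|A\|_{m_0}$. The formula $\pi(B)[A]=[BA]$ extends to a representation of $\mathfrak A$, which we call the *system seen from an excitation*.

The form is invariant under $\tau_x$. It is also invariant under $\alpha_t$, by (2.6) and $\|(e^{-itH}-e^{-itE})\psi_n\|\to0$. Hence $W(a)[A]=[\alpha_a(A)]$ defines a strongly continuous unitary group, with $W(a)\pi(B)W(a)^*=\pi(\alpha_a(B))$.

Finally, apply the series of Lemma 2.2(a) to $(U_x\psi_n)_x$. By (2.6), its $j$-th term has $\ell^2$ norm at most $C\|AQ_j\|r_j^{dm_0}$. This is summable uniformly in $n$, so
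$$
[A]=\sum_j\pi(A)\pi(Q_j)[e_j]\qquad\text{for }A\in\mathcal L. \tag{2.8}
$$

**Definition** (Break point). A *break point* is a nonzero $\xi\in\mathcal K$ such that $\pi(A)\xi=0$ for all $A\in\mathcal L$.

At a break point, the excitation near the observer has been removed by an almost local operator. What was removed has energy and momentum in $S$. By (2.7), something remains far away, and it too has energy and momentum in $S$. The next two statements make this precise.

**Proposition 2.3.** *The space $\mathcal K$ contains a break point.*

**Lemma 2.4.** *If $\mathcal K$ contains a break point, then $\kappa\in S+S$.*

Two more lemmas give the converse directions.

**Lemma 2.5.** *We have $S+S\subseteq S$, and no point of $S+S$ is tight.*

**Lemma 2.6.** *If all points of $S$ with energy at most $E$ are particle points, then $E$ is good.*

*Proof of Theorem 1.2.* By Proposition 2.3 and Lemma 2.4, every point of $S\setminus(S+S)$ with energy below $E_*$ is tight. Together with Lemmas 2.1 and 2.5, this gives the first assertion.

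The lowest energy in $S+S$ is $2\gamma$, so the infimum in the theorem is at least $\min\{2\gamma,E_*\}$. It is at most $2\gamma$ by Lemmas 2.1 and 2.5, and at most $E_*$ by Lemma 2.6. ∎

We now prove the last three lemmas.

*Proof of Lemma 2.4.* The break points, together with $0$, form a nonzero closed subspace $\mathcal K_0$. It is invariant under $W$, because $\mathcal L$ is invariant under $\alpha$. Let $k\in\mathbb R\times\mathbb T^d$ belong to the spectrum of $W$ on $\mathcal K_0$, and take a real $f\in C_c^\infty$ with $f(k)=1$.

The self-adjoint operator $\int\check f(a)W(a)\,da$ does not vanish on $\mathcal K_0$, and it sends $[A]$ to $[A_f]$. Hence there are $\xi\in\mathcal K_0$ and $A\in\mathcal L$ such that $B=A_f\in\mathcal L$ satisfies $(\xi,[B])\ne0$.

We claim that $B^*\Omega\ne0$. Otherwise $B^*\in\mathcal L$, so $\pi(B)^*\xi=0$, and (2.8) gives $(\xi,[B])=0$. The vector $B^*\Omega$ is orthogonal to $\Omega$, since $B\Omega=0$. By (2.4), the set $-\operatorname{supp}f$ meets $S$.

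Next, $\sum_x\|BU_x\psi_n\|^2\to\|[B]\|^2>0$, whereas (2.7) gives
$$
\sum_x|\langle\Omega,BU_x\psi_n\rangle|^2=\sum_x|\langle B^*\Omega,U_x\psi_n\rangle|^2\to0 .
$$
So for large $n$, some vector $BU_x\psi_n$ has a nonzero component in $\Omega^\perp$. By (2.4), the set $\Delta_n+\operatorname{supp}f$ meets $S$.

Let $n\to\infty$ and then shrink the support of $f$ to $k$. Since $S$ is closed, both $-k$ and $\kappa+k$ belong to $S$. Their sum is $\kappa$. ∎

*Proof of Lemma 2.5.* The inclusion is known [4], but we need the vectors that prove it. Let $\kappa_1,\kappa_2\in S$, and let $\Delta$ be a neighborhood of $\kappa_1+\kappa_2$. Choose $B_i=(A_i)_{f_i}$ with $B_i\Omega\neq0$ and $f_i$ supported sufficiently close to $\kappa_i$. By (2.4), $B_i^*\Omega=0$, and
$$
\phi_y=B_1\tau_y(B_2)\Omega\in\mathcal H(\Delta).
$$
By (2.2), $\|\phi_y\|\to\|B_1\Omega\|\,\|B_2\Omega\|>0$ as $|y|\to\infty$. Thus $\kappa_1+\kappa_2\in S$.

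For local $A$ we have $\langle A\Omega,U_x\phi_y\rangle=\omega(A^*\tau_x(B_1)\tau_{x+y}(B_2))$. Commute $\tau_x(B_1)$ to the left end, where it gives zero. This bounds the expression by $C(1+|x|)^{-d-1}$, uniformly in $y$. Doing the same with $\tau_{x+y}(B_2)$ shows that it tends to zero as $|y|\to\infty$, for each $x$. So the right side of (2.5) tends to zero along $\phi_y$, and the left side does not. ∎

*Proof of Lemma 2.6.* Cover the compact set of points of $S$ with energy at most $E$ by finitely many neighborhoods as in (1.1). Take a subordinate smooth partition of unity, and expand the functions $u_i$ in Fourier series. We obtain finitely many $\varphi_i\in\mathcal D$ such that every $\psi\in\mathcal H_E\cap\Omega^\perp$ can be written as
$$
\psi=\sum_{i,x}c_{i,x}U_x\varphi_i,
$$
where $c\in\ell^2$ depends linearly and boundedly on $\psi$. For $A\in\mathcal L$, the norm $\|\tau_y(A)U_x\varphi_i\|$ decays rapidly in $|x-y|$, by (2.2). Young's inequality gives (G1).

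Now let $B$ be local with $\omega(B)=0$. Then $\langle U_x\varphi_i,BU_y\varphi_j\rangle$ is the expectation of three almost local operators of mean zero, centered at $x$, $0$ and $y$. One of these points is at distance at least $\frac12\max(|x|,|y|)$ from the other two. By (2.1), the matrix element decays rapidly in $|x|+|y|$. Hence the compression of $B$ to $\mathcal H_E$ is compact.

Suppose that the states given by density matrices $\rho_n$ on $\mathcal H_E$ converge to $\phi$. Let $\rho$ be a weak\* limit point of $\rho_n$ in the trace class, so that $\rho\ge0$ and $\operatorname{tr}\rho\le1$. Compactness gives $\phi(B)=\operatorname{tr}(\rho B)$ for the operators $B$ above. Therefore $\phi=\operatorname{tr}(\rho\,\cdot)+(1-\operatorname{tr}\rho)\,\omega$, which proves (G2). ∎

### 2.4 Existence of break points

We first show that positive energy forces some vacuum test to respond. Condition (G2) then provides the break point.

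*Proof of Proposition 2.3.* Let $g$ be a filter of width $\eta$, and put $Z=(h-\omega(h))_g$. This is a self-adjoint element of $\mathcal L$. For $A\in\mathfrak A_\infty$,
$$
\sum_x[\tau_x(Z),A]=\int\check g(t)\,\alpha_t\big(\delta(\alpha_{-t}(A))\big)\,dt=\delta(A),
$$
with absolute convergence by (2.2). Hence $H\psi=\sum_x\tau_x(Z)\psi$ for $\psi\in\mathfrak A_\infty\Omega$. For such vectors, Lemma 2.2(b) gives
$$
\langle\psi,H\psi\rangle\le C\sum_jr_j^{-k}N_{e_j}(\psi). \tag{2.9}
$$

Take $k=2dm_0+1$. By (2.6), the $j$-th term is at most $Cr_j^{-1}\|\psi\|^2$ on $\mathcal H_{E+2\eta}$, so both sides are continuous on that space. Each $\psi_n$ is a limit of vectors $f(H)A\Omega\in\mathcal H_{E+2\eta}$ with $f\in C_c^\infty$ and $A$ local. Thus (2.9) holds for $\psi_n$, and dominated convergence yields
$$
0<E\le C\sum_jr_j^{-k}\|[e_j]\|^2 .
$$

Choose $j$ with $[e_j]\ne0$. The state defined by this vector is a weak\* limit of mixtures of the vectors $e_jU_x\psi_n\in\mathcal H_{E+2\eta}$. By (G2) it is normal. Its cyclic subspace in $\mathcal K$ is therefore a multiple of the irreducible representation $\mathcal H$. Any copy of $\Omega$ in it is a break point. ∎

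It remains to build the tests. We use a decoupling argument familiar in quantum information, see for instance [6]. Clustering gives decoupling across a shell of width comparable to $r^d$. Such a wide shell does no harm, because almost local tails decay faster than every power.

*Proof of Lemma 2.2.* For $R>r$, factor $\mathcal H=\mathcal V_1\otimes\mathcal V_2\otimes\mathcal V_3$ according to $\Lambda_r$, $\Lambda_R\setminus\Lambda_r$ and $\Lambda_R^c$. Let $\rho_1,\rho_3,\rho_{13}$ be the marginals of $\Omega$. The local operators outside $\Lambda_R$ act irreducibly on $\mathcal V_3$. Expanding in matrix units on $\mathcal V_1$, and using (2.1) and Kaplansky's density theorem,
$$
\|\rho_{13}-\rho_1\otimes\rho_3\|_1\le Cq^{2|\Lambda_r|}|\Lambda_r|e^{-\mu(R-r)}.
$$
This is at most $1/4$ if $R=C_0r^d$ with $C_0$ large.

Purify $\rho_1$ by $\zeta\in\mathcal V_1\otimes\mathcal V_1'$, and $\rho_3$ by $\zeta'\in\mathcal V_3'\otimes\mathcal V_3$ with $\mathcal V_3'$ infinite-dimensional. By Uhlmann's theorem [25], the best overlap between purifications of two states is their fidelity, which is at least one minus half their trace-norm distance. So there is an isometry $V:\mathcal V_2\to\mathcal V_1'\otimes\mathcal V_3'$ with $|\langle\zeta\otimes\zeta',V\Omega\rangle|\ge7/8$. Define
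$$
\Pi_r=V^*\big(|\zeta\rangle\langle\zeta|\otimes1\big)V\in\mathfrak A(\Lambda_R).
$$
Then $0\le\Pi_r\le1$ and $\omega(\Pi_r)\ge1/2$. An operator $B\in\mathfrak A(\Lambda_r)$ commutes with $V$, so $\|B\Pi_r\|\le\|B\zeta\|=\|B\Omega\|$. Approximating $A\in\mathcal L$ by such an operator, we get
$$
\|A\Pi_r\|\le2r^{-m}\|A\|_m .
$$

Let $g$ be a filter of width $\eta$. Put $F_j=(\Pi_{r_j})_g/\omega(\Pi_{r_j})$ and $e_j=1-F_j$. These operators are self-adjoint. By (2.4), $F_j\Omega=\Omega$ and $e_j\mathcal H_E\subseteq\mathcal H_{E+\eta}$. Also $\|F_j\|\le C$ and $\|F_j\|_m\le C_mr_j^{dm}$. For $A\in\mathcal L$,
$$
\|AF_j\|\le2\int|\check g(t)|\,\|\alpha_{-t}(A)\Pi_{r_j}\|\,dt\le C_mr_j^{-m}\|A\|_m. \tag{2.10}
$$

The product $Q_j=F_1\cdots F_{j-1}$ fixes $\Omega$. It satisfies $\|Q_j\|\le C^j$ and $\|Q_j\|_m\le C_m^jr_{j-1}^{dm}=C_m^jr_j^{m/2}$. Applying (2.10) to $AQ_j\in\mathcal L$,
$$
\|AQ_{j+1}\|\le C_m^{j+1}r_j^{-m/2}\|A\|_m=C_m^{j+1}r_{j+1}^{-m/(4d)}\|A\|_m .
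$$
Since $C_m^j=O(r_j)$, the bound in (a) follows with $m=4d(k+1)$. The series in (a) telescopes, because $Q_je_j=Q_j-Q_{j+1}$.

For (b), apply (a) on both sides of $Z$ to get $Z=\sum_{i,j}e_iQ_i^*ZQ_je_j$. Use (a) with exponent $2k+1$ on the side with the larger index. This gives $\|Q_i^*ZQ_j\|\le C_k(r_ir_j)^{-k}\|Z\|_m$ for a suitable $m$. The Cauchy–Schwarz inequality completes the proof. ∎

### 2.5 Analytic bands

We now pass to the quotient by translations. For $\varphi,\varphi'\in\mathcal D$ set
$$
\langle\varphi,\varphi'\rangle_p=\sum_xe^{-ip\cdot x}\langle\varphi,U_x\varphi'\rangle .
$$
By (2.2), this is continuous in $p$. It is the density of the spectral measure of $P$ with respect to normalized Haar measure, so it is positive semidefinite for every $p$. Let $\mathcal H^p$ be the Hilbert space it defines.

The group $e^{itH}$ preserves $\mathcal D$ and induces a strongly continuous unitary group $e^{itH(p)}$ on $\mathcal H^p$. For Schwartz functions $f$, the operator $f(H)$ induces $f(H(p))$. In particular $H(p)\ge\gamma$. These are the fibers of $H$ in the decomposition $\Omega^\perp=\int^\oplus\mathcal H^p\,dp$.

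*Proof of Lemma 2.1.* At a particle point, the adjoint of (1.1) is bounded below. After centering and rescaling the $A_i$, Parseval's identity gives (2.5).

Conversely, suppose that (2.5) holds on an open neighborhood $I\times O$ of $(E_0,p_0)\in S$, and put $\varphi_i=A_i\Omega$. Apply (2.5) to $u(P)f(H)\varphi$, with $u\in C_c(O)$, $f\in C_c^\infty(I)$ and $\varphi\in\mathcal D$. By Parseval's identity, both sides are integrals of continuous functions against $|u|^2$. So the inequality holds in every fiber over $O$. By density,
$$
\|w\|_p^2\le\sum_i|\langle\varphi_i,w\rangle_p|^2\qquad\text{for }p\in O,\ w\in\operatorname{Ran}1_I(H(p)). \tag{2.11}
$$
These ranges are therefore finite-dimensional.

Choose $0<\sigma<E_0/4$ such that $[E_0-4\sigma,E_0+4\sigma]$ lies in $I$ and contains no eigenvalue of $H(p_0)$ other than $E_0$. Take a smooth $f\ge0$ supported in $\{0<|E-E_0|<4\sigma\}$ and equal to $1$ on $J=\{\sigma\le|E-E_0|\le3\sigma\}$. The continuous function $\sum_i\langle\varphi_i,f(H)\varphi_i\rangle_p$ vanishes at $p_0$. By (2.11), it is at least $1$ whenever $H(p)$ has an eigenvalue in $J$. After shrinking $O$, there are no such eigenvalues.

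Let $I'=(E_0-2\sigma,E_0+2\sigma)$, and let $\chi$ be smooth and equal to $1_{I'}$ outside $J$. Then $\chi(H(p))=1_{I'}(H(p))$ on $O$. The matrix $(\langle\varphi_i,\chi(H)\varphi_j\rangle_p)$ is continuous and positive semidefinite. By (2.11), its nonzero eigenvalues are at least $1$, and its rank equals that of $1_{I'}(H(p))$. So this rank is a constant $\nu$ near $p_0$, and $\nu\ge1$ because $(E_0,p_0)\in S$.

Relabel and shrink $O$ so that
$$
\Gamma(p)=\big(\langle A_i\Omega,\chi(H)A_j\Omega\rangle_p\big)_{i,j\le\nu}
$$
is uniformly positive on $O$. Then (1.1) is a bounded bijection for $\Delta=I'\times O$. Under it, $H$ is multiplication by $\Gamma(p)^{-1}\Gamma'(p)$, where $\Gamma'$ is defined like $\Gamma$ with $\delta(A_j)$ in place of $A_j$.

It remains to show that $F(p)=\langle A\Omega,\chi(H)B\Omega\rangle_p$ is analytic near $p_0$, for local $A,B$ of mean zero. Let $\chi_n$ be the convolution of $1_{I'}$ with the centered Gaussian density of variance $1/n$, so that $|\check\chi_n(t)|\le Ce^{-t^2/2n}$. Define
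$$
F_n(p)=\sum_xe^{-ip\cdot x}\int\check\chi_n(t)\,\omega\big([A^*,\alpha_{(t,x)}(B)]\big)\,dt .
$$
By (2.1), $F_n$ is holomorphic and bounded by $Ce^{Cn}$ on a fixed complex neighborhood of $\mathbb T^d$. For real $p\in O$,
$$
F_n(p)=\langle A\Omega,\chi_n(H)B\Omega\rangle_p-\langle B^*\Omega,\chi_n(-H)A^*\Omega\rangle_{-p}=F(p)+O(e^{-n\sigma^2/2}).
$$
Indeed, the spectra of $H(p)$ and $-H(-p)$ stay at distance at least $\sigma$ from the endpoints of $I'$.

For $p=p'+ip''$ close to $p_0$ with $p''\neq0$, apply the two-constants theorem to $z\mapsto(F_{n+1}-F_n)(p'+zp''/|p''|)$ on an upper half-disc of fixed small radius. It gives
$$
|F_{n+1}(p)-F_n(p)|\le Ce^{-(1-\theta)n\sigma^2/2+\theta Cn},
$$
where $\theta$ is the harmonic measure of the arc seen from $i|p''|$. Since $\theta\to0$ as $p''\to0$, the functions $F_n$ converge uniformly on a complex neighborhood of $p_0$. Hence $F$ is analytic there. ∎

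## 3 Ground states for which every energy is good

This section proves Proposition 1.1. We treat invertible states first. We then give a criterion in terms of local constraints and verify it for the AKLT model. Perturbations come last.

### 3.1 Invertible states

*Proof of Proposition 1.1, first case.* Stability gives (G1), and hence (2.6), at every energy $E$. Let $n_x$ be the projection at site $x$ onto the orthogonal complement of the vector defining the product state. The operator $Z_x=(\mathrm{id}\otimes\omega')(\beta(n_x))$ is positive and has $\omega(Z_x)=0$. So the operators $\tau_{-x}(Z_x)$ form a bounded family of self-adjoint elements of $\mathcal L$. Lemma 2.2(b) and (2.6) give
$$
\sum_x\langle\psi,Z_x\psi\rangle\le C\|\psi\|^2\qquad\text{for }\psi\in\mathcal H_E .
$$

Let $\phi$ be a limit as in (G2). By Fatou's lemma, $\Phi=(\phi\otimes\omega')\circ\beta$ satisfies $\sum_x\Phi(n_x)<\infty$. Thus $\Phi$ is the norm limit, as $r\to\infty$, of its conditionings on $n_x=0$ outside $\Lambda_r$. Each of these is normal with respect to the product state. Hence $\phi\otimes\omega'$ is normal with respect to $\omega\otimes\omega'$, and its restriction $\phi$ is normal. ∎

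### 3.2 Constraints that can be repaired locally

Let $(n_i)_{i\in\mathcal I}$ be local projections with supports of bounded diameter, each site lying in boundedly many supports. A vector $\xi$ in a representation of $\mathfrak A$ *solves* $X\subseteq\mathcal I$ if $n_i\xi=0$ for all $i\in X$. Let $G_X$ be the projection onto the solutions. It is a local operator when $X$ is finite.

**Lemma 3.1.** *Let $\omega$ be a translation-invariant ground state. Suppose that there are $c>0$ and $\ell<\infty$ such that:*

*(F1) $\omega$ is the unique state vanishing on every $n_i$;*

*(F2) $\sum_{i\in X}n_i\ge c(1-G_X)$ for every finite $X$;*

*(F3) for every $X$ and $i\notin X$ there are at most $\ell$ contractions $T_s$, supported within distance $\ell$ of the support of $n_i$, such that whenever $\xi$ solves $X$, each $T_s\xi$ solves $X\cup\{i\}$ and $\max_s\|T_s\xi\|\ge c\|\xi\|$;*

*(F4) $H\ge c\sum_in_i$ as quadratic forms.*

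*Then $\omega$ is gapped and stable, and $E_*=\infty$.*

*Proof.* The states vanishing on every $n_i$ form a face, so $\omega$ is pure by (F1). It follows that the only solutions of $\mathcal I$ in $\mathcal H$ are the multiples of $\Omega$. Now (F2) and (F4) give $\gamma\ge c^2$.

Let $\phi$ be a limit as in (G2). By (F4), $\sum_i\phi(n_i)<\infty$. If $\phi$ is not normal, its normalized part $\phi'$ disjoint from $\omega$ also has $\sum_i\phi'(n_i)<\infty$. Choose a finite $Y$ with $\sum_{i\notin Y}\phi'(n_i)<c$. By (F2), the GNS space of $\phi'$ contains a nonzero solution of $\mathcal I\setminus Y$. Finitely many applications of (F3) produce a nonzero solution of $\mathcal I$. By (F1) this vector defines $\omega$, contradicting disjointness. So (G2) holds at every energy.

To prove stability, let $X_r$ be the set of constraints supported in $\Lambda_{2r}$, and write $G_r=G_{X_r}$. We claim that
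$$
\|G_rBG_r\|\le\omega(B)+C_kr^{-k}\qquad\text{for }B\in\mathfrak A(\Lambda_r),\ 0\le B\le1, \tag{3.1}
$$
for every $k$. We add the other constraints one at a time, as one does with boundary spins in [23].

For finite $X\supseteq X_r$, let $\lambda_X$ be the maximum of $\langle\xi,B\xi\rangle$ over unit solutions of $X$. By (F1) and weak\* compactness, $\lambda_X\downarrow\omega(B)$ as $X\uparrow\mathcal I$. Put $K=\sum_{i\in X}n_i$, take a filter $g$ of width $c$, and define
$$
\tilde B=\int\check g(t)\,e^{itK}Be^{-itK}\,dt .
$$
By (F2), $\tilde BG_X=G_XBG_X$. So a maximizer $\xi$ satisfies $\tilde B\xi=\lambda_X\xi$.

Given $i\notin X$, choose $T$ from (F3) with $\|T\xi\|\ge c$. Since $T\xi$ solves $X\cup\{i\}$,
$$
\lambda_{X\cup\{i\}}\|T\xi\|^2\ge\langle T\xi,BT\xi\rangle=\langle T\xi,\tilde BT\xi\rangle\ge\lambda_X\|T\xi\|^2-\|[\tilde B,T]\| .
$$
By the Lieb–Robinson bound for $K$, the commutator decays faster than any power of the distance from $\Lambda_r$ to the support of $n_i$, uniformly in $X$ and $r$. Summing over $i\notin X_r$ proves (3.1).

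Now let $A\in\mathcal L$, and let $A_r$ be a best approximation to $A$ in $\mathfrak A(\Lambda_r)$. Applying (3.1) to a multiple of $A_r^*A_r$ shows that $\|AG_r\|$ decays faster than any power of $r$. With $G_0=1$, we have $A=\sum_{r\ge1}AG_{r-1}(1-G_r)$. By Cauchy–Schwarz and (F2),
$$
\|A\psi\|^2\le C_A\sum_{r\ge1}r^{-d-2}\sum_{i\in X_r}\langle\psi,n_i\psi\rangle .
$$
The same bound holds for $\tau_x(A)$, with boxes centered at $x$ and the same constant. Summing over $x$ and using (F4) gives stability, and with it (G1). ∎

The hexagonal AKLT model has a spin $3/2$ at each vertex. Its interaction on a bond $b$ is the projection $h_b$ onto total spin $3$. We regard each unit cell as a site of $\mathbb Z^2$, and use three published facts.

- There is exactly one state $\omega$ with $\omega(h_b)=0$ for all $b$ [15].
- Represent the spin at $x$ by homogeneous cubic polynomials in $(u_x,v_x)$. For $b=\{x,y\}$, the kernel of $h_b$ consists of the polynomials divisible by $s_b=u_xv_y-v_xu_y$ [15].
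- The bonds have a periodic covering by finite blocks with the following property [22]. Let $n_i$ project onto the orthogonal complement of the common kernel of the $h_b$ in block $i$. Each block shares vertices with at most $z$ others, and for such pairs $n_in_j+n_jn_i\ge-\epsilon(n_i+n_j)$, where $z\epsilon<1$.

*Proof of Proposition 1.1, second case.* We apply Lemma 3.1 to these projections $n_i$. The first fact is (F1), and it also shows that $\omega$ is a translation-invariant ground state. The third gives $(\sum_{i\in X}n_i)^2\ge(1-z\epsilon)\sum_{i\in X}n_i$ for every finite $X$, which implies (F2). Each $n_i$ is at most a constant times the sum of the $h_b$ in its block. Since $H=\sum_bh_b$ on the core of local vectors, (F4) follows.

For (F3) it suffices to repair one bond at a time. Let $Y$ be a set of bonds, and let $b=\{x,y\}\notin Y$. Let $s$ be the product of the $s_{b'}$ over the bonds of $Y$ touching $x$ or $y$. On the spins at $x$, $y$ and their neighbors, define four operators by
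$$
T(s\Phi)=s\,s_b\,\partial\partial'\Phi,\qquad \partial\in\{\partial_{u_x},\partial_{v_x}\},\quad\partial'\in\{\partial_{u_y},\partial_{v_y}\},
$$
and by zero on the orthogonal complement of the multiples of $s$. The polynomial $\Phi$ is homogeneous of positive degree at $x$ and at $y$. By Euler's identity, the four operators are jointly injective on the multiples of $s$. There are finitely many local patterns, so the upper and lower bounds are uniform.

In any representation, a vector is a polynomial with vector coefficients in the variables of any given finite set of vertices. Suppose that it is annihilated by $h_{b'}$ for all $b'\in Y$. The $s_{b'}$ are pairwise coprime, so the vector has the form $s\Phi$. Its image under $T$ is divisible by $s\,s_b$. If $b'\in Y$ touches neither $x$ nor $y$, then $s_{b'}$ divides $\Phi$, and hence divides $\partial\partial'\Phi$. So the image satisfies all the bonds of $Y\cup\{b\}$. Composing these operators over the missing bonds of a block and normalizing gives (F3). ∎

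### 3.3 Weak perturbations

We follow the stability argument of [8, 18], with Lemma 2.2(b) in place of frustration-freeness.

For finite $\Lambda$ let $H_s=H+s\sum_{x\in\Lambda}\tau_x(v)$. For a suitable filter $g$ of width $\gamma/2$, put $v_x^s=\int\check g(t)e^{itH_s}\tau_x(v)e^{-itH_s}dt$. The spectral flow [5, 20] consists of unitaries $u_s\in\mathfrak A$, $|s|\le1$, with $u_0=1$ and the following properties.

- We have $\frac{d}{ds}(u_s^*H_su_s)=\sum_{x\in\Lambda}u_s^*v_x^su_s$.
- The vector $u_s\Omega$ is the ground state of $H_s$, as long as that ground state stays simple with gap at least $\gamma/2$.
- Let $\beta_\Lambda(A)=u_s^*Au_s$. The maps $\tau_{-x}\beta_\Lambda\tau_x$ send bounded subsets of $\mathfrak A_\infty$ to bounded subsets, uniformly in $x$, $s$ and $\Lambda$.
- As $\Lambda\uparrow\mathbb Z^d$, the $\beta_\Lambda$ converge pointwise to an automorphism $\beta$ commuting with translations.

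*Proof of Proposition 1.1, last assertion.* While the gap stays at least $\gamma/2$, the vector $\Omega$ is an eigenvector of each $u_s^*v_x^su_s$. Integrating the first property,
$$
u_s^*H_su_s=H+c_s+\sum_{x\in\Lambda}\tau_x(Z_x),
$$
where $c_s\in\mathbb R$ and the $Z_x\in\mathcal L$ are self-adjoint with $\|Z_x\|_m\le C_m|s|$.

Stability and uniform boundedness give $N_A(\psi)\le C\|A\|_{m_0}^2\langle\psi,H\psi\rangle$ for some $m_0$. By Lemma 2.2(b), the last sum lies between $-C|s|H$ and $C|s|H$, with $C$ independent of $\Lambda$. If $C|s|\le1/4$, then
$$
u_s^*H_su_s-c_s\ge\tfrac34H, \tag{3.2}
$$
so the ground state is simple with gap at least $3\gamma/4$. By continuity of the spectrum in $s$, (3.2) holds on the whole interval $C|s|\le1/4$.

Evaluate (3.2) at $\beta_\Lambda(A)\Omega$ for local $A$, and let $\Lambda\uparrow\mathbb Z^d$. Write $\omega_s=\omega\circ\beta$, and let $\delta_s$ be the derivation of $h+sv$. Lower semicontinuity gives
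$$
\omega_s(A^*\delta_s(A))\ge\tfrac34\langle\beta(A)\Omega,H\beta(A)\Omega\rangle .
$$
Thus $\omega_s$ is a translation-invariant ground state. In its GNS representation $(\mathcal H,\beta,\Omega)$, its Hamiltonian satisfies $H'\ge\frac34H$. So it is gapped. It is also stable, since $\beta$ preserves $\mathfrak A_\infty$ and commutes with translations.

Finally, states of bounded $H'$-energy have bounded mean $H$-energy. They are therefore uniformly close in norm to their normalized compressions to $\mathcal H_E$, when $E$ is large. By (G2) for $H$, their weak\* limits are norm limits of normal states, and so are normal. Hence every energy is good for $\omega_s$. ∎
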